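\documentclass{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\bsx}{{\boldsymbol x}}
\newcommand{\bsN}{{\boldsymbol N}}
\newcommand{\shift}{{\mathsf\Sigma}}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\Curv}{Curv}
\DeclareMathOperator{\gn}{gn}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\height}{height}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{H}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

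\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{chunk}[theorem]{}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{theorem}

\begin{document}

\title{Comparing Betti sequences of modules over a local ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13D02, 13D07, 13D40, 13H10}
\keywords{Betti numbers, curvature, granularity, multiplicity,
complete intersection}

\begin{abstract}
Let $R$ be a local ring. The curvature of a finitely generated
$R$-module is the exponential rate of growth of its Betti numbers. We
prove that the modules of infinite projective dimension have at most
$\edim R-\depth R$ distinct curvatures. If $R$ is Cohen-Macaulay, these
numbers $\gamma$ satisfy the sharp inequality
$\prod(1+\gamma)\le\mult R$. We also show that over every complete
intersection the even and odd Betti polynomials of some module differ
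as much as the known upper bound allows. This answers two questions of
Avramov, Seceleanu and Yang.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\fm,k)$ be a commutative noetherian local ring; all modules in
this paper are finitely generated. The {\it curvature} of an $R$-module
$M$, written $\curv_RM$, is the exponential rate of growth of its Betti
numbers; precise definitions are in Section \ref{prelim}. This
invariant is due to Avramov \cite{av96,av98}. It is zero when $M$ has
finite projective dimension, and lies between $1$ and $\curv_Rk$
otherwise. We keep the ring fixed and ask which patterns of growth its
modules can display. Set
$$\Curv(R)=\{\curv_RM\mid \pd_RM=\infty\}.$$

Suppose that the Poincar\'e series of all $R$-modules are rational with
a common denominator. Each element of $\Curv(R)$ is then the reciprocal
of a root of that denominator, so the set is finite. This applies to
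complete intersections, Golod rings and generalized Golod rings; see
\cite{av94,su98}. Finiteness also follows from the work of Lescot
\cite{le85} when $\fm^3=0$. However, Poincar\'e series can be
irrational \cite{an82}, and a common denominator need not exist even
over a Koszul algebra \cite{ro05}. This leaves the following

\begin{question}
\label{q1}
Is the set $\Curv(R)$ finite for every local ring $R$?
\end{question}

\noindent
The question belongs with the growth problems in \cite[4.2, 4.3]{av98},
although we have not found it stated in print. The closest results
known to us are those of Puthenpurakal \cite{pu25,pu26}, who obtains
numerical restrictions when a Cohen-Macaulay ring has a module with
$1\le\curv_RM<\curv_Rk$. In the opposite direction, Kimura
\cite[Section 3]{ki26} shows that the residue fields of the
localizations of one affine algebra can have infinitely many different
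curvatures.

Our main result, Theorem \ref{main}, answers Question \ref{q1}
affirmatively: the set $\Curv(R)$ has at most $\edim R-\depth R$
elements. When $R$ is Cohen-Macaulay, Corollary \ref{cm} bounds all of
them at once in terms of the multiplicity:
$$\prod_{\gamma\in\Curv(R)}(1+\gamma)\le\mult R.$$
Equality can hold with any number of factors. Curvatures of {\it pairs}
of modules behave differently: over one ring of length $9$ they can be
dense in an interval; see Proposition \ref{pairs}.

Our second topic is the case of a complete intersection $R$. Here the
even and the odd Betti numbers of $M$ are eventually given by two
polynomials. The {\it granularity} $\gn_RM$ is one more than the degree
of their difference, and is zero if they agree. Let $I^\square$ be the
ideal generated by the quadratic relations of the associated graded
ring of $R$, and set $n=\codim R-\height I^\square$. It is known that
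$\gn_RM\le\max\{n-1,0\}$; see \ref{upper}. Avramov, Seceleanu and Yang
ask in the introduction of \cite{asy}:

\begin{question}
\label{q2}
Let $R$ be a complete intersection with $n\ge2$. Is there an $R$-module
whose Betti sequence is not eventually polynomial? Is there one of
granularity $n-1$?
\end{question}

\noindent
They answer the first part when $R$ is homogeneous, and when
$\codim R\le4$ and $k$ is algebraically closed \cite[1.4]{asy}. Theorem
\ref{granularity} answers both parts affirmatively for all $R$, using
modules annihilated by $\fm^2$.

Both answers use a length count found in work of Dao and Veliche
\cite[Section 3]{dv09}. They compare $\Ext^i_R(M,N)$ with the Betti
numbers of $M$ by counting lengths in the complex obtained from a
minimal resolution of $M$ and the module $N$. For Question \ref{q1} we
iterate this count, taking for coefficients high syzygies of the other
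modules. For Question \ref{q2} we find coefficients for which the count
can be carried out exactly.

Two further ideas come from earlier work. Huneke, \c{S}ega and Vraciu
\cite{hsv04} and Gerko \cite{ge04} showed that modules with vanishing
Tor force an artinian ring to be large, and Altmann and
Sather-Wagstaff \cite{asw} bounded the number of such modules by the
codepth. We assume no vanishing; the point is that modules of different
curvatures behave asymptotically as if their Tor vanished. Also, Lemma
\ref{ghost} is a form of the ghost lemma, as used in \cite{abim}.
Finiteness theorems in a similar spirit, for ideals in graded Lie
algebras of finite depth, are due to F\'elix, Halperin and Thomas
\cite{fht09}.

Section \ref{prelim} contains definitions and background. Section
\ref{artinian} treats artinian and Cohen-Macaulay rings. Theorem
\ref{main} is proved in Section \ref{general}, and Section \ref{ci}
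deals with Question \ref{q2}.

\section{Preliminaries}
\label{prelim}

We begin with numerical sequences, then pass to modules and collect the
facts needed from the literature.

\begin{definition}
The {\it curvature} of a sequence $\{x_i\}_{i\ge0}$ of non-negative
real numbers is
$$\curv\{x_i\}=\limsup_{i\to\infty}\sqrt[i]{x_i}.$$
\end{definition}

\begin{proposition}
\label{sequences}
Let $\{x_i\}_{i\ge0}$ be a sequence of positive real numbers, and let
$\alpha,\alpha'$ be real numbers with $0<\alpha<\curv\{x_i\}<\alpha'$.
Infinitely many integers $b$ satisfy all of the following conditions.
\begin{enumerate}[\rm\quad(1)]
\item $x_b\ge\alpha^b$.
\item $x_i\le\alpha^{i-b}x_b$ for $0\le i\le b$.
\item $x_i\le(\alpha')^{i-b}x_b$ for $i\ge b$.
\end{enumerate}
\end{proposition}

\begin{proof}
The sequence $\{x_i/\alpha^i\}$ is unbounded. Hence there are
arbitrarily large $p$ such that $x_p/\alpha^p\ge1$ and
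$x_p/\alpha^p\ge x_i/\alpha^i$ for all $i\le p$. Fix such a $p$. Since
$x_i/(\alpha')^i$ tends to zero, it attains its maximum on the set
$i\ge p$ at some index $b$. This gives (3). For $p\le i\le b$ it also
gives $x_i\le(\alpha')^{i-b}x_b\le\alpha^{i-b}x_b$. In particular
$x_b/\alpha^b\ge x_p/\alpha^p$, so (1) and the remaining cases of (2)
follow from the choice of $p$.
\end{proof}

We write $\ell(-)$ for length and $\nu(-)$ for the minimal number of
generators. The $i$-th Betti number and the $i$-th syzygy of $M$ are
denoted by $\beta_i(M)$ and $\Omega^iM$, and
$P_M(t)=\sum_i\beta_i(M)t^i$ is the Poincar\'e series. Unadorned tensor
products are over $R$.

\begin{definition}
For $R$-modules $M$ and $N$ set
$$\curv_RM=\curv\{\beta_i(M)\}\quad\text{and}\quad
\curv_R(M,N)=\curv\{\nu(\Ext^i_R(M,N))\}.$$
The second number is the exponential analogue of the complexity of a
pair; see \cite{dgs}. Note that $\curv_R(k,N)$ is the curvature of the
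sequence of Bass numbers of $N$.
\end{definition}

The next statement is the length count behind \cite[3.2, 3.3]{dv09}.

\begin{chunk}
\label{count}
Let $(F,\partial)$ be a complex of finitely generated free modules and
$N$ a module of finite length. If $C_i$ is the image of
$\partial_i\otimes N$, then additivity of length gives
$$\ell(\HH_i(F\otimes N))=\ell(N)\rank F_i-\ell(C_i)-\ell(C_{i+1}).$$
In particular, $\ell(\Tor_i^R(M,N))\le\beta_i(M)\ell(N)$ for every
module $M$.
\end{chunk}

\begin{chunk}
\label{matlis}
Let $R$ be artinian and let $N^\vee$ be the Matlis dual of $N$. One has
$\ell(N^\vee)=\ell(N)$ and $\nu(N^\vee)=\ell(\Soc N)$, and
$\Ext^i_R(M,N)^\vee\cong\Tor_i^R(M,N^\vee)$. Every module $X$ satisfies
$\nu(X)\le\ell(X)\le\ell(R)\nu(X)$. Together with \ref{count}, this
yields
$$\curv_R(M,N)=\curv\{\ell(\Tor_i^R(M,N^\vee))\}\le\curv_RM.$$
\end{chunk}

\begin{chunk}
\label{basic}
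\cite[4.2]{av98} If $\pd_RM<\infty$, then $\curv_RM=0$. Otherwise,
$1\le\curv_RM\le\curv_Rk<\infty$.
\end{chunk}

\begin{chunk}
\label{tate}
\cite{ta57} Let $(Q,\fn)$ be a regular local ring, and let
$z_1,\dots,z_e$ minimally generate $\fn$. Let $R=Q/(f_1,\dots,f_c)$,
where $f_1,\dots,f_c$ is a regular sequence in $\fn^2$, and write
$f_j=\sum_ia_{ij}z_i$ with $a_{ij}\in\fn$. The minimal free resolution
of $k$ over $R$ is
$$R\langle\xi_1,\dots,\xi_e,T_1,\dots,T_c\rangle,\qquad
\partial\xi_i=z_i,\qquad\partial T_j=\sum_ia_{ij}\xi_i,$$
where the $\xi_i$ are exterior variables of degree $1$ and the $T_j$
are divided power variables of degree $2$. Hence
$P_k(t)=(1+t)^{e-c}/(1-t)^c$.
\end{chunk}

\begin{chunk}
\label{upper}
Let $R$ be a complete intersection of codimension $c$. By \cite{gu74},
$(1-t^2)^cP_M(t)$ is a polynomial for each module $M$. The granularity
$\gn_RM$ is the order of the pole of $P_M(t)$ at $t=-1$, taken to be
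zero if there is no pole. One has
$$\gn_RM\le\max\{c-\height I^\square-1,\,0\}.$$
This bound is due to Avramov, Packauskas and Walker; a proof is given in
\cite{asy}.
\end{chunk}

\section{Curvature of modules over artinian rings}
\label{artinian}

Except in Corollary \ref{cm}, the ring $R$ is artinian in this section.
The main step is Lemma \ref{descent}. It says that tensoring with a
high syzygy of $M$ divides the length per generator of a coefficient
module by about $1+\curv_RM$, and keeps Tor small against modules of
lower curvature. As these statements hold only in the limit, we work
with sequences of coefficient modules.

\begin{definition}
For a sequence $\bsN=\{N_j\}$ of non-zero modules and a module $M$, set
$$\rho(\bsN)=\limsup_{j\to\infty}\frac{\ell(N_j)}{\nu(N_j)}
\quad\text{and}\quad
\tau_n(M,\bsN)=\limsup_{j\to\infty}
\frac{\ell(\Tor_n^R(M,N_j))}{\nu(N_j)}.$$
One has $1\le\rho(\bsN)\le\ell(R)$, and
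$\tau_n(M,\bsN)\le\beta_n(M)\rho(\bsN)$ by \ref{count}. We say that
$\bsN$ is {\it small for $M$} if $\curv\{\tau_n(M,\bsN)\}<\curv_RM$.
\end{definition}

\begin{lemma}
\label{descent}
Let $M,L_1,\dots,L_s$ be modules with $\curv_RL_i<\curv_RM$ for all
$i$, where $s\ge0$, and let $\bsN$ be small for each of them. If
$0<\alpha<\curv_RM$, then there is a sequence $\bsN'$ that is small for
$L_1,\dots,L_s$ and satisfies
$$\rho(\bsN')\le\frac{\rho(\bsN)}{1+\alpha}.$$
\end{lemma}

\begin{proof}
After increasing $\alpha$, we can choose $\eta<\alpha$ that exceeds
$\curv\{\tau_n(M,\bsN)\}$ and all the numbers $\curv_RL_i$. Write
$\beta_u=\beta_u(M)$ and $\Omega^u=\Omega^uM$. All $\beta_u$ are
positive, since $\curv_RM>0$. Passing to a subsequence of $\bsN$ does
not increase $\rho$ or any $\tau_n$. By a diagonal argument we may thus
assume that the limits
$$\rho=\lim_{j\to\infty}\frac{\ell(N_j)}{\nu(N_j)}\quad\text{and}\quad
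a_u=\lim_{j\to\infty}\frac{\ell(\Omega^u\otimes N_j)}{\nu(N_j)}$$
exist for all $u\ge0$. From now on we write $\tau_n(-)$ for
$\tau_n(-,\bsN)$.

The module $\Omega^u\otimes N_j$ is a quotient of $N_j^{\beta_u}$ and
needs $\beta_u\nu(N_j)$ generators. Hence
$\beta_u\le a_u\le\rho\beta_u$, and $\curv\{a_u\}=\curv_RM$. For each
$u\ge0$ there is an exact sequence
\begin{equation}
\label{four}
0\to\Tor_{u+1}^R(M,N_j)\to\Omega^{u+1}\otimes N_j\to N_j^{\beta_u}
\to\Omega^u\otimes N_j\to0.
\end{equation}
Counting lengths, we get $a_u+a_{u+1}\le\rho\beta_u+\tau_{u+1}(M)$.

First, we choose the syzygies. By Proposition \ref{sequences} there is
an infinite set $\mathcal B$ of positive integers $b$ such that
$$a_{b+1}\ge\alpha^{b+1}\quad\text{and}\quad
a_u\le\alpha^{u-b-1}a_{b+1}\quad\text{for}\quad 0\le u\le b.$$
The numbers $\varepsilon_b=\tau_{b+1}(M)/a_{b+1}$ tend to zero along
$\mathcal B$, so we may assume $\varepsilon_b\le1/2$. We have
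$a_b+(1-\varepsilon_b)a_{b+1}\le\rho\beta_b$. Since
$a_{b+1}\ge\alpha a_b$, this implies
\begin{equation}
\label{ratio}
\frac{a_b}{\beta_b}\le\frac{\rho}{1+(1-\varepsilon_b)\alpha}.
\end{equation}
It also implies $a_{b+1}\le2\rho\beta_b$, and therefore
\begin{equation}
\label{record}
\alpha^{b+1}\le2\rho\beta_b\quad\text{and}\quad
\beta_u\le2\rho\,\alpha^{u-b-1}\beta_b\quad\text{for}\quad0\le u\le b.
\end{equation}

Second, let $L$ be one of the modules $L_i$, and set
$$T(n,u)=\limsup_{j\to\infty}
\frac{\ell(\Tor_n^R(L,\Omega^u\otimes N_j))}{\nu(N_j)}.$$
Split \eqref{four} into two short exact sequences and apply
$\Tor^R(L,-)$. Using \ref{count} for the term on the left of
\eqref{four}, we obtain for all $n,u\ge0$ the inequality
$$T(n,u+1)\le T(n+1,u)+\beta_u\tau_n(L)+\beta_n(L)\tau_{u+1}(M).$$
Apply it $b$ times. As $T(n+b,0)\le a_0\beta_{n+b}(L)$ by \ref{count},
the result is
$$T(n,b)\le a_0\beta_{n+b}(L)
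+\sum_{w=0}^{b-1}\beta_{n+w}(L)\tau_{b-w}(M)
+\sum_{w=0}^{b-1}\beta_{b-1-w}\tau_{n+w}(L).$$
By the choice of $\eta$, the first two terms add up to at most
$C(b+1)\eta^{n+b}$, with $C$ independent of $n$ and $b$. For fixed $n$,
the first inequality in \eqref{record} shows that this is $o(\beta_b)$
along $\mathcal B$. The second inequality in \eqref{record} bounds the
last term, and we conclude that
$$\limsup_{b\in\mathcal B}\frac{T(n,b)}{\beta_b}
\le2\rho\sum_{w\ge0}\alpha^{-w-2}\tau_{n+w}(L).$$
Choose $\theta$ with $\curv\{\tau_n(L)\}<\theta<\curv_RL$. Then
$\theta<\alpha$, so there is a constant $C'$ with
\begin{equation}
\label{small}
\limsup_{b\in\mathcal B}\frac{T(n,b)}{\beta_b}\le C'\theta^n
\quad\text{for all}\quad n\ge0.
\end{equation}

Finally, for each $b\in\mathcal B$ choose $j$ so large that the module
$N'_b=\Omega^b\otimes N_j$ satisfies
$$\frac{\ell(N'_b)}{\nu(N_j)}\le a_b+\frac{\beta_b}b
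\quad\text{and}\quad
\frac{\ell(\Tor_n^R(L,N'_b))}{\nu(N_j)}\le T(n,b)+\frac{\beta_b}b$$
for all $n\le b$ and all $L\in\{L_1,\dots,L_s\}$. Since
$\nu(N'_b)=\beta_b\nu(N_j)$, the inequalities \eqref{ratio} and
\eqref{small} show that $\bsN'=\{N'_b\}_{b\in\mathcal B}$ has the
required properties.
\end{proof}

\begin{theorem}
\label{product}
Let $R$ be an artinian local ring and $N$ a non-zero $R$-module. If
$M_1,\dots,M_s$ have pairwise distinct curvatures and
$\curv_R(M_i,N)<\curv_RM_i$ for each $i$, then
$$\ell(N)\ge\ell(\Soc N)\cdot\prod_{i=1}^s(1+\curv_RM_i).$$
\end{theorem}

\begin{proof}
Set $\gamma_i=\curv_RM_i$. We may assume $\gamma_1>\dots>\gamma_s$.
Choose numbers $\alpha_i$ with $0<\alpha_i<\gamma_i$. By \ref{matlis},
the constant sequence $\bsN$ with value $N^\vee$ is small for every
$M_i$, and $\rho(\bsN)=\ell(N)/\ell(\Soc N)$. Apply Lemma \ref{descent}
$s$ times; in the $i$-th step take $M=M_i$ and $\alpha=\alpha_i$, with
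$M_{i+1},\dots,M_s$ as the remaining modules. This produces a sequence
$\bsN'$ with
$$1\le\rho(\bsN')\le\rho(\bsN)\cdot\prod_{i=1}^s(1+\alpha_i)^{-1}.$$
Now let each $\alpha_i$ tend to $\gamma_i$.
\end{proof}

\begin{remark}
For $s=1$, the theorem says that $\curv_R(M,N)=\curv_RM$ whenever
$\ell(N)<(1+\curv_RM)\ell(\Soc N)$. This is a version for curvature of
the criteria in \cite[3.4, 3.5]{dv09}. Related inequalities involving a
single rate of growth appear in \cite{lm20,pu25,pu26}. What is new here
is that the contributions of different rates multiply.
\end{remark}

\begin{corollary}
\label{cm}
If $R$ is a Cohen-Macaulay local ring, then $\Curv(R)$ has at most
$\log_2(\mult R)$ elements, and
$$\prod_{\gamma\in\Curv(R)}(1+\gamma)\le\mult R.$$
\end{corollary}

\begin{proof}
Extension of scalars to $R[X]_{\fm R[X]}$ preserves Betti numbers and
multiplicity, so we may assume that $k$ is infinite. There is then a
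maximal regular sequence $\bsx$ such that $S=R/\bsx R$ has length
$\mult R$. If $\pd_RM=\infty$, the module $M'=\Omega^{\dim R}M$ is
maximal Cohen-Macaulay. Thus the Betti numbers of $M'/\bsx M'$ over $S$
are those of $M'$ over $R$, and so $\Curv(R)\subseteq\Curv(S)$.

Apply Theorem \ref{product} over $S$, with $N$ the injective envelope
of $k$. It gives $\prod(1+\gamma)\le\ell(S)$, where $\gamma$ ranges
over any finite subset of $\Curv(S)$. Each factor is at least $2$ by
\ref{basic}, and both assertions follow.
\end{proof}

\begin{remark}
\label{sharp}
The inequality is sharp for every number of factors. Let
$e_1,\dots,e_s$ be distinct positive integers, let
$R_i=k[x_1,\dots,x_{e_i}]/(x_1,\dots,x_{e_i})^2$, and set
$R=R_1\otimes_k\dots\otimes_kR_s$. As $R$ is flat over $R_i$, the
$R$-module $R\otimes_{R_i}k$ has curvature $e_i$. Moreover,
$\ell(R)=\prod_i(1+e_i)$. Thus equality holds in Corollary \ref{cm},
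and it follows that $\Curv(R)=\{e_1,\dots,e_s\}$.
\end{remark}

The numbers $\curv_R(M,N)$ obey no finiteness theorem of this kind. The
use of a parameter of infinite order in the example below follows
Jorgensen and \c{S}ega \cite{js04}.

\begin{proposition}
\label{pairs}
Let $k$ be a field containing a unit $\lambda$ that is not a root of
unity. Set $B=k[x,y]/(x,y)^2$ and $R=B\otimes_kB$. The numbers
$\curv_R(M,N)$, where $M$ and $N$ have length $3$, include a dense
subset of the interval $[1,2]$.
\end{proposition}

\begin{proof}
Let $p,q$ be coprime positive integers, and let $\sigma$ be the
automorphism of $B$ with $\sigma(x)=\lambda^qx$ and
$\sigma(y)=\lambda^{-p}y$. View $R$-modules as $B$-bimodules. Let
$M=B$, and let $L$ be $B$ with the left action twisted by $\sigma$.

Set $W=kx\oplus ky$. The normalized Hochschild complex, which has terms
$L\otimes_kW^{\otimes n}$, computes $\Tor^R(M,L)$. Since $W^2=0$, its
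differential vanishes on $W\otimes_kW^{\otimes n}$. On
$1\otimes W^{\otimes n}$ it is the map $1+(-1)^nT$ from $W^{\otimes n}$
to $W\otimes_kW^{\otimes(n-1)}=W^{\otimes n}$, where
$$T(w_1\otimes\dots\otimes w_n)
=\sigma(w_n)\otimes w_1\otimes\dots\otimes w_{n-1}.$$
If $\kappa_n$ is the dimension of its kernel, then
$\ell(\Tor_n^R(M,L))=\kappa_n+\kappa_{n+1}$ for $n\ge1$.

On the span of the words with $i$ letters $x$ and $j$ letters $y$, the
operator $T^n$ is multiplication by $\lambda^{qi-pj}$. On the kernel it
is the identity. Thus $\kappa_n=0$ unless $n=m(p+q)$ for some $m$, and
then $\kappa_n\le D$, where $D=\binom n{mp}$ is the number of words
with $(i,j)=(mp,mq)$. At most $n\sqrt D$ of these words are proper
powers of shorter words. The others fall into rotation classes of size
$n$. On the span of each such class, $T$ has characteristic polynomial
$X^n-1$, so $(-1)^{n+1}$ is an eigenvalue. Hence
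$\kappa_n\ge D/n-\sqrt D$. By \ref{matlis} and Stirling's formula,
$$\curv_R(M,L^\vee)=r^{-r}(1-r)^{-(1-r)}\quad\text{with}\quad
r=p/(p+q).$$
As $r$ ranges over the rational numbers in $(0,1)$, these values are
dense in $[1,2]$.
\end{proof}

\section{Arbitrary local rings}
\label{general}

We now answer Question \ref{q1} with no hypothesis on the ring. The
proof comes after three lemmas.

\begin{theorem}
\label{main}
For every local ring $R$, the set $\Curv(R)$ has at most
$\edim R-\depth R$ elements.
\end{theorem}

We record two consequences first.

\begin{corollary}
Let $R$ be a local ring.
\begin{enumerate}[\rm\quad(1)]
\item There is an $\varepsilon>0$ such that any two $R$-modules have
curvatures that are equal or differ by at least $\varepsilon$.
\item The numbers $\curv_R(k,N)$ take at most $\edim R-\depth R$
non-zero values.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate. For (2) we may assume that $R$ is complete, with
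normalized dualizing complex $D$. The Bass numbers of $N$ are the ranks
of the modules in a minimal free resolution $G$ of
$\mathbf R\!\operatorname{Hom}_R(N,D)$; see \cite[18.2.32]{cfh}. Since
$\HH(G)$ is bounded, a tail of $G$ is the minimal resolution of a
module. Thus $\curv_R(k,N)$ is zero or belongs to $\Curv(R)$.
\end{proof}

In the rest of this section, $c=\edim R-\depth R$, and $K$ is the
Koszul complex on a minimal generating set of $\fm$. Thus $\HH_0(K)=k$,
each $\HH_p(K)$ is annihilated by $\fm$, and $\HH_p(K)=0$ for $p>c$. By
a {\it free complex} we mean a complex $X$ of finitely generated free
modules with $X_n=0$ for $n<0$. For such a complex set
$$h_n(X)=\ell(\HH_n(X\otimes K)).$$
This is finite, because $\fm$ annihilates $\HH(X\otimes K)$. The first
lemma extends the inequality in \ref{count} to this setting.

\begin{lemma}
\label{convolution}
If $X$ and $Y$ are free complexes, then
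$$h_n(X\otimes Y)\le\sum_uh_u(X)\rank Y_{n-u}.$$
\end{lemma}

\begin{proof}
The left side depends only on $Y_{\le n+1}$. Filter this complex by the
subcomplexes $Y_{\le v}$. The induced finite filtration of
$X\otimes Y_{\le n+1}\otimes K$ has as $v$-th quotient a direct sum of
$\rank Y_v$ copies of $\shift^v(X\otimes K)$. Now use the long exact
sequences in homology.
\end{proof}

\begin{lemma}
\label{ghost}
Let $f$ be a composition of $c+1$ morphisms of free complexes, each of
which has its matrix entries in $\fm$. Then $\HH(f\otimes K)=0$.
\end{lemma}

\begin{proof}
Let $K^{(p)}$ be the subcomplex of $K$ that agrees with $K$ in degrees
above $p$, consists of the cycles in degree $p$, and is zero in lower
degrees. Then $K^{(0)}=K$, the complex $K^{(c+1)}$ is exact, and
$K^{(p)}/K^{(p+1)}$ maps quasi-isomorphically onto $\shift^p\HH_p(K)$.
For each free complex $X$ we get an exact sequence, natural in $X$:
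$$\HH(X\otimes K^{(p+1)})\to\HH(X\otimes K^{(p)})
\to\HH(X\otimes\shift^p\HH_p(K)).$$
Let $J^p(X)$ be the image of $\HH(X\otimes K^{(p)})$ in
$\HH(X\otimes K)$. If $g\colon X\to Y$ has entries in $\fm$, then
$g\otimes\HH_p(K)=0$. Hence $\HH(g\otimes K)$ maps $J^p(X)$ into
$J^{p+1}(Y)$. Since $J^0(X)=\HH(X\otimes K)$ and $J^{c+1}(X)=0$ for all
$X$, the assertion follows.
\end{proof}

For a free complex $F$, let $F_{<b}$ be the subcomplex formed by the
terms of degree less than $b$, and set $F_{\ge b}=F/F_{<b}$.

\begin{lemma}
\label{key}
Let $F^0,\dots,F^c$ be minimal free resolutions of modules
$M_0,\dots,M_c$. Let $b_0,\dots,b_c$ be positive integers with sum $n$,
and set
$$Y^i=\bigotimes_{a<i}F^a_{\ge b_a}\otimes
\bigotimes_{a>i}\shift F^a_{<b_a}.$$
Then there is an inequality
$$\prod_{a=0}^c\beta_{b_a}(M_a)\le\sum_{i=0}^ch_n(F^i\otimes Y^i).$$
\end{lemma}

\begin{proof}
Let $\delta_i\colon F^i_{\ge b_i}\to\shift F^i_{<b_i}$ be the morphism
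given by the differential of $F^i$ in degree $b_i$, and by zero in all
other degrees. Its entries are in $\fm$. Up to sign,
$\HH_n(\delta_i\otimes Y^i\otimes K)$ is the connecting map of the
exact sequence
$$0\to F^i_{<b_i}\otimes Y^i\otimes K\to F^i\otimes Y^i\otimes K
\to F^i_{\ge b_i}\otimes Y^i\otimes K\to0.$$
Its kernel thus has length at most $h_n(F^i\otimes Y^i)$.

Set $X=\bigotimes_aF^a_{\ge b_a}$. Up to the order of the factors, the
morphisms $\delta_i\otimes Y^i$ for $i=c,c-1,\dots,0$ compose to a
morphism $X\to\bigotimes_a\shift F^a_{<b_a}$. By Lemma \ref{ghost}, it
induces the zero map on $\HH_n(X\otimes K)$. The length of the kernel
of a composition is at most the sum of the lengths of the kernels, so
$h_n(X)\le\sum_ih_n(F^i\otimes Y^i)$. Finally, $X$ is minimal and starts
in degree $n$. Therefore $\HH_n(X\otimes K)\cong X_n\otimes k$, which
has length $\prod_a\beta_{b_a}(M_a)$.
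\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $M_0,\dots,M_c$ are modules of infinite projective
dimension with curvatures $\gamma_0<\dots<\gamma_c$. Choose real
numbers
$$0<\theta_0<\alpha_0<\gamma_0<\alpha'_0<\theta_1<\alpha_1<\gamma_1
<\alpha'_1<\dots<\theta_c<\alpha_c<\gamma_c<\alpha'_c.$$
For each $a$, let $b_a\ge1$ satisfy the conditions of Proposition
\ref{sequences} for the Betti sequence of $M_a$ and the numbers
$\alpha_a,\alpha'_a$. Set $B_a=\beta_{b_a}(M_a)$, and keep the notation
of Lemma \ref{key}.

Fix $i$ and write $\theta=\theta_i$. For a free complex $Y$ set
$\|Y\|=\sum_v\theta^{-v}\rank Y_v$. This quantity is multiplicative on
tensor products, and $\rank Y_v\le\theta^v\|Y\|$. If $a<i$, then
$\alpha'_a<\theta$, and Proposition \ref{sequences}(3) gives
$$\|F^a_{\ge b_a}\|\le
B_a\theta^{-b_a}\sum_{u\ge0}(\alpha'_a/\theta)^u.$$
If $a>i$, then $\theta<\alpha_a$, and Proposition \ref{sequences}(2)
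gives
$$\|\shift F^a_{<b_a}\|\le
B_a\theta^{-b_a-1}\sum_{u\ge1}(\theta/\alpha_a)^u.$$
Both geometric series converge. Moreover,
$h_u(F^i)=\ell(\HH_u(M_i\otimes K))$ vanishes for $u>\edim R$. Lemma
\ref{convolution} now provides a constant $C_i$, independent of
$b_0,\dots,b_c$, such that
$$h_n(F^i\otimes Y^i)\le\sum_uh_u(F^i)\,\theta^{n-u}\,\|Y^i\|
\le C_i\,\theta_i^{\,b_i}\prod_{a\ne i}B_a.$$

Substitute these bounds in Lemma \ref{key} and divide by $\prod_aB_a$.
Since $B_i\ge\alpha_i^{b_i}$ by Proposition \ref{sequences}(1), we get
$$1\le\sum_{i=0}^cC_i\,(\theta_i/\alpha_i)^{b_i}.$$
But $\theta_i<\alpha_i$, and every $b_i$ can be taken arbitrarily
large. This is a contradiction.
\end{proof}

\begin{remark}
The bound in Theorem \ref{main} is optimal up to a factor of $2$. For
$j\ge2$ the ring $k[x,y]/(x,y)^j$ is Golod, with
$P_k(t)=(1+t)/(1-t-jt^2)$; see \cite[5.3.4]{av98}. Its residue field
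has curvature $(1+\sqrt{1+4j})/2$. Take a tensor product of such rings
for distinct values of $j$, with one factor $k[z]/(z^2)$ if needed. As
in Remark \ref{sharp}, this gives for each $c$ an artinian ring of
embedding dimension $c$ with at least $\lceil c/2\rceil$ non-zero
curvatures. We do not know the exact maximum.
\end{remark}

\section{Granularity of modules over complete intersections}
\label{ci}

In this section $R$ is a complete intersection. The following theorem
settles both parts of Question \ref{q2}.

\begin{theorem}
\label{granularity}
Set $n=\codim R-\height I^\square$. For every integer $g$ with
$0\le g\le\max\{n-1,0\}$, there is an $R$-module $M$ with $\fm^2M=0$
and $\gn_RM=g$.
\end{theorem}

In view of \ref{upper}, these are all the granularities that occur over
$R$. In particular:

\begin{corollary}
Every $R$-module has an eventually polynomial Betti sequence if and
only if $\height I^\square\ge\codim R-1$. \qed
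\end{corollary}

Completion changes neither the modules annihilated by $\fm^2$ nor their
Betti numbers, so we may assume that $R$ is presented as in \ref{tate}.
Let $S=k[x_1,\dots,x_e]$ be the associated graded ring of $Q$, where
$x_i$ is the class of $z_i$. The ideal $I^\square$ of $S$ is generated
by the classes of $f_1,\dots,f_c$ in $\fn^2/\fn^3$. The ring
$R^\square=S/I^\square$ satisfies
$$R^\square_1=\fm/\fm^2,\qquad R^\square_2=\fm^2/\fm^3,\qquad
\dim R^\square=e-c+n.$$

Let $F$ be the resolution of $k$ described in \ref{tate}, and set
$V_i=F_i\otimes k$. Let $B$ be a graded quotient ring of $R^\square$.
Replacing the entries of the differential of $F$ by their classes in
$\fm/\fm^2$, we obtain maps
$$d\colon V_i\otimes_kB_j\to V_{i-1}\otimes_kB_{j+1}.$$
Reading the equation $\partial^2=0$ in $\fm^2/\fm^3$ shows that
$d^2=0$. Thus $(V\otimes_kB,d)$ is the usual linear part of $F$, with
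coefficients in $B$.

\begin{lemma}
\label{linear}
There is an integer $s\ge0$ such that $(V\otimes_kB,d)$ is exact at
$V_i\otimes_kB_j$ for all $i\ge0$ and all $j>s$.
\end{lemma}

\begin{proof}
Grade $V$ by the total degree in the variables $T_1,\dots,T_c$. Then
$d=d'+d''$, where $d'$ preserves this degree and $d''$ lowers it by
one. The complex $(V\otimes_kB,d')$ is a direct sum of shifts of the
Koszul complex on $x_1,\dots,x_e$ with coefficients in $B$. The
homology of that Koszul complex has finite length. Hence there is an
$s$ such that $d'$ is exact at $V_i\otimes_kB_j$ for all $i$ and all
$j>s$.

Let $z\in V_i\otimes_kB_j$ be a non-zero $d$-cycle, with $j>s$. Its
component of highest $T$-degree is a $d'$-cycle. So this component
equals $d'y$ for some $y\in V_{i+1}\otimes_kB_{j-1}$ of the same
$T$-degree. The $d$-cycle $z-dy$ involves only lower $T$-degrees, and
induction shows that $z$ is a $d$-boundary.
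\end{proof}

Fix such an $s$. We turn $B_s$ and $B_{s+1}$ into an $R$-module. Let
$G$ be a free $R/\fm^2$-module with $G/\fm G=B_s$, so that
$\fm G=R^\square_1\otimes_kB_s$. Let $U\subseteq\fm G$ be the kernel of
the surjective multiplication map $R^\square_1\otimes_kB_s\to B_{s+1}$,
and set $M_B=G/U$. Then
$$\fm^2M_B=0,\qquad M_B/\fm M_B=B_s,\qquad\fm M_B=B_{s+1},$$
and the action of $\fm/\fm^2$ is given by multiplication in $B$.

\begin{proposition}
\label{formula}
With $H(t)=\sum_{u\ge0}(\rank_kB_{s+1+u})\,t^u$, one has
$$P_{M_B}(t)=P_k(t)\cdot\big(\ell(M_B)-(1+t)H(-t)\big).$$
\end{proposition}

\begin{proof}
Write $M=M_B$, and let $r_i$ be the length of the image of
$\partial_i\otimes M$; note that $r_0=0$. Since $F\otimes M$ computes
$\Tor^R(k,M)$, the count in \ref{count} reads
\begin{equation}
\label{betti}
\beta_i(M)=\ell(M)\beta_i(k)-r_i-r_{i+1}.
\end{equation}
The map $\partial_i\otimes M$ annihilates $F_i\otimes\fm M$ and takes
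values in $F_{i-1}\otimes\fm M$. Therefore $r_i$ is the rank of the
first map in the sequence
$$V_i\otimes_kB_s\to V_{i-1}\otimes_kB_{s+1}\to\dots
\to V_0\otimes_kB_{s+i}\to0.$$
This sequence is exact by Lemma \ref{linear}, so
$$r_i=\sum_{u=0}^{i-1}(-1)^u\beta_{i-1-u}(k)\rank_kB_{s+1+u}.$$
In other words, $\sum_ir_it^i=t\,P_k(t)H(-t)$. Substituting in
\eqref{betti} gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{granularity}]
For $g=0$ take $M=k$; see \ref{tate}. Assume $1\le g\le n-1$. Since
$e-c+g+1\le\dim R^\square$, there is a graded quotient ring $B$ of
$R^\square$ of dimension $e-c+g+1$. Up to a power of $t$ and a
polynomial summand, $H(t)$ is the Hilbert series of $B$. Hence $H(-t)$
has a pole of order $e-c+g+1$ at $t=-1$. By Proposition \ref{formula}
and \ref{tate},
$$P_{M_B}(t)=\frac{\ell(M_B)(1+t)^{e-c}}{(1-t)^c}
-\frac{(1+t)^{e-c+1}H(-t)}{(1-t)^c}.$$
The first term has no pole at $t=-1$, and the second has a pole of
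order exactly $g$. Thus $\gn_RM_B=g$.
\end{proof}

\end{document}
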